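# A polylogarithmic approximation for unrelated machines with arbitrary precedence constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an $O(\log^5 n/\log\log n)$-approximation for scheduling $n$ jobs with arbitrary precedence constraints on unrelated machines, for both makespan and total weighted completion time. Polylogarithmic ratios were previously known for precedence graphs that are forests. When the jobs have unit length and preassigned machines, our ratio is $O(\log^3 n)$. This answers a question of Davies, Kulkarni, Rothvoss, Sandeep, Tarnawski and Zhang, and refutes their $n^{\varepsilon}$-hardness conjecture unless $\mathrm{NP}=\mathrm{ZPP}$. The method extends scheduling by random delays from trees to all partial orders: the delay is a random Lipschitz function on a metric found by linear programming.

## 1. Introduction

There are $n$ jobs and $m$ machines. Job $j$ has a release date $r_j\in\mathbb Z_{\ge0}$ and takes time $p_{ij}\in\mathbb Z_{>0}\cup\{\infty\}$ on machine $i$. Machine $i$ is *eligible* for $j$ if $p_{ij}<\infty$, and every job has an eligible machine. A strict partial order $\prec$ on the jobs is given.

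A schedule runs each job without interruption on one machine, no earlier than its release date. Each machine runs one job at a time. If $j\prec k$, then $k$ cannot start before $j$ completes. We minimize the makespan or a nonnegatively weighted sum of completion times. These problems are denoted $R|\mathrm{prec},r_j|C_{\max}$ and $R|\mathrm{prec},r_j|\sum w_jC_j$.

### Previous results

Makespan has a 2-approximation on unrelated machines without precedence constraints [LST], and on identical machines with them [Gr]. Related machines with precedence constraints admit an $O(\log m/\log\log m)$-approximation [Li].

For unrelated machines with precedence constraints, Shmoys, Stein and Wein [SSW] obtained a polylogarithmic ratio for makespan when the order is a disjoint union of chains. Kumar, Marathe, Parthasarathy and Srinivasan [KMPS] obtained polylogarithmic ratios for both objectives when the underlying undirected graph is a forest; see also [Th]. For general orders, to my knowledge, no ratio $n^{o(1)}$ was known.

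The question was open even when each job has exactly one eligible machine. This case generalizes job shop scheduling and is called *Unique-Machine Precedence Scheduling* (UMPS). Davies et al. [D22] conjectured that, for some $\varepsilon>0$, unit-length UMPS is NP-hard to approximate within $n^\varepsilon$. They asked whether this conjecture holds or a polylogarithmic approximation exists. In July 2026, Guruswami, Ren and Tang [GRT] recorded the question as open.

The known lower bounds for makespan assume that NP has no (randomized) quasi-polynomial algorithms. They are $(\log n)^{\gamma}$, for some $\gamma>0$, for unit-length UMPS [GRT], and $(\log n)^{1-\varepsilon}$ for general lengths [MS].

### New results

**Theorem 1.** *For $R|\mathrm{prec},r_j|C_{\max}$ and $R|\mathrm{prec},r_j|\sum w_jC_j$, there is a randomized algorithm with expected polynomial running time that always achieves the following ratios, for every partial order.*

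| Processing times | Ratio |
|---|---|
| arbitrary | $O(\log^5 n/\log\log n)$ |
| $p_{ij}\in\{1,\infty\}$ | $O(\log^4 n)$ |
| one eligible machine per job (UMPS) | $O(\log^4 n/\log\log n)$ |
| unit-length UMPS | $O(\log^3 n)$ |

Thus the conjecture of [D22] is false unless $\mathrm{NP}=\mathrm{ZPP}$. The ratios hold against an explicit linear program, whose value can be computed deterministically. So the gap version of the conjecture is false unless $\mathrm P=\mathrm{NP}$. Together with [GRT, MS], and under their assumptions, the approximability of makespan is $(\log n)^{\Theta(1)}$ in all four cases.

The same tools give an $O(\log^3 n)$-approximation for graph bandwidth (Section 6).

### The idea

Our schedule resembles the multicast schedule of Haeupler, Hershkowitz and Wajc [HHW], which builds on the random delays of Leighton, Maggs and Rao [LMR]. Simultaneous multicast is an instance of unit-length UMPS whose precedence graph is a forest and whose machines are network edges. In [HHW], the trees are cut into short paths, shifted by random delays, and executed in consecutive frames of small congestion. The cuts are cheap because of a telescoping argument: each light edge of a heavy path decomposition halves the size of the remaining subtree.

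For general orders, congestion and dilation are too weak as lower bounds. Take $k$ layers of $k$ unit jobs, with one machine per layer and each layer preceding the next. Both parameters equal $k$, but the optimum is $k^2$.

We therefore let a linear program choose completion times $C_j$ together with a metric $d$ on the jobs. The metric spreads out the work of each machine and satisfies
$$d(j,k)\le C_k-C_j\qquad\text{whenever } j\prec k.$$
Consequently, **for every $L$-Lipschitz function $f$, the times $LC_j+f(j)$ respect the order.** We use a random such $f$ as the delay and again execute frames of small congestion. Growth of balls plays a role analogous to halving of subtrees. Each distance scale costs the logarithm of the local growth, and these costs telescope to $O(\log n)$.

Several ideas are borrowed.

- Spreading metrics come from [ENRS, BKRV]. LP metrics were used for scheduling with communication delays in [D20].
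- The moment argument of Section 4 follows Feige's analysis of bandwidth [Fe].
- The delay function combines exponential clocks, as in [MPX], with local volume growth, as in [FRT, KLMN].
- We use filtering [LV] and geometric grouping of completion times [HSSW].

Apart from polynomial-time linear programming, the proofs are self-contained. We write $z^+=\max(z,0)$ and let $B(u,\rho)$ denote a closed ball. A "power of two" may have a negative exponent.

## 2. The linear program

Assume $n\ge4$. We may also assume $m\le n^2$, as follows. List the $n$ fastest machines of each job. If a job runs outside its list, then some machine on its list holds no job, and moving the job there increases no completion time. So machines on no list can be deleted.

The variables are $C_j$, $d(j,k)$, $x_{ij}$ and $y_{ijk}$, all nonnegative. Here $j,k$ are jobs and $i$ is eligible for $j$; sums always omit ineligible pairs. Put $q_j=\sum_i p_{ij}x_{ij}$. The constraints are:

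- **(L1)** $\sum_i x_{ij}=1$ for all $j$.
- **(L2)** $C_j\ge r_j+q_j$ for all $j$, and $C_k-C_j\ge q_k$ for all $j\prec k$.
- **(L3)** $d$ is a pseudometric, $d(j,k)\le C_j+C_k$ for all $j,k$, and $d(j,k)\le C_k-C_j$ for all $j\prec k$.
- **(L4)** $\sum_i y_{ijk}\le d(j,k)$ for all $j,k$.
- **(L5)** For every machine $i$, job $k$ and power of two $R$,
$$\sum_{j:\,p_{ij}\le R}p_{ij}\Big(x_{ij}-\frac{y_{ijk}}{R}\Big)^+\le 3R .$$

Constraint (L5) holds automatically if $R<1$ or if $R$ exceeds the sum of all finite processing times. Positive parts are linearized with auxiliary variables. So the program has polynomial size. Its objective is $\max_jC_j$ or $\sum_jw_jC_j$.

**Lemma 2.** *The completion times of any feasible schedule extend to a feasible solution.*

*Proof.* Let $x_{ij}$ indicate that $j$ runs on $i$. Set $d(j,k)=|C_j-C_k|$ and $y_{ijk}=x_{ij}d(j,k)$. Constraints (L1)–(L4) are immediate.

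In (L5), job $j$ contributes at most $p_{ij}$. It contributes only if it runs on $i$, with $p_{ij}\le R$ and $|C_j-C_k|<R$. Such jobs occupy disjoint subintervals of $[C_k-2R,\,C_k+R]$. ∎

Theorem 1 now follows by applying the next theorem to an optimal solution.

**Theorem 3.** *Given a rational feasible solution of (L1)–(L5), one can find in expected polynomial time a feasible schedule in which every job $j$ completes by time $4\alpha C_j$, where $\alpha$ obeys the bounds in the table of Theorem 1.*

## 3. Random delays on a metric space

We need a delay that varies slowly but remains unpredictable given its values at distant points.

**Lemma 4.** *Let $(X,d)$ be a pseudometric space with at most $n$ points. Let $\mathcal D$ be a set of $s$ consecutive powers of two with maximum $\Delta^*$, and let $L=50(\lceil\ln n\rceil+s)$. There is a random function $f:X\to\mathbb R$ with the following properties.*

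*(a) For all $\Delta\in\mathcal D$, all $u\in X$ and all intervals $I$,*
$$\Pr\big[f(u)\in I \,\big|\, (f(v))_{v:\,d(u,v)\ge\Delta}\big]\le 4|I|/\Delta .$$

*(b) With probability at least $7/8$, all $u,v\in X$ satisfy $|f(u)-f(v)|\le L\,d(u,v)$ and $|f(u)|\le L\Delta^*$.*

*Proof.* **Construction.** Fix $\Delta\in\mathcal D$ and put $\rho=\Delta/4$. Define the deterministic quantities
$$\lambda(u)=\ln\frac{|B(u,7\rho)|}{|B(u,\rho)|},\qquad 
\gamma(u)=\max_{z\in X}\lambda(z)\Big(1-\frac{2d(u,z)}{\rho}\Big)^+,$$
$$\varphi(u,c)=\min\Big\{1,\Big(2-\frac{d(u,c)}{\rho}\Big)^+\Big\},\qquad 
\varepsilon_c=\frac1{|B(c,4\rho)|}.$$
Note that $\gamma(u)\ge\lambda(u)\ge0$. Draw independent exponential variables $\xi_c$ of mean one, for $c\in X$, and set
$$a(u,c)=\frac{\exp\big(-2\gamma(u)(1-\varphi(u,c))\big)}{\varepsilon_c+\xi_c},\qquad 
W(u)=\max_{c\in X}\varphi(u,c)\,a(u,c).$$
Do this independently at every scale, adding a subscript $\Delta$ where needed. Define
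$$f(u)=\sum_{\Delta\in\mathcal D}\frac\Delta4\,\ln W_\Delta(u).$$

**Step 1: bounds on $W$.** Let $Y(u)=|B(u,\rho)|\min_{c\in B(u,\rho)}\xi_c$. This variable is exponential with mean one. Every $c\in B(u,\rho)$ has $\varphi(u,c)=1$ and $\varepsilon_c\le1/|B(u,\rho)|$. Also, $\varepsilon_c\ge1/n$ for all $c$. Hence
$$e^{-Y(u)}\le\frac{|B(u,\rho)|}{1+Y(u)}\le W(u)\le n. \tag{1}$$

**Step 2: proof of (a).** Fix $u$ and let $U=\{c:d(u,c)<2\rho\}$. For deterministic numbers $h_c>0$,
$$\frac1{W(u)}=\min_{c\in U}\frac{\varepsilon_c+\xi_c}{h_c}.$$
Thus, for $z>0$,
$$\Pr[1/W(u)>z]=e^{-\Phi(z)},\qquad\text{where }\ \Phi(z)=\sum_{c\in U}(h_cz-\varepsilon_c)^+ .$$
For $c\in U$ we have $U\subseteq B(c,4\rho)$, so $\sum_{c\in U}\varepsilon_c\le1$. The function $\Phi$ is continuous and piecewise linear, with $\Phi(0)=0$. Away from its breakpoints,
$$z\Phi'(z)=\sum_{c\in U:\,h_cz>\varepsilon_c}h_cz\le\Phi(z)+1 .$$
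Therefore $-\ln W(u)$ has a density, whose value at $\ln z$ is
$$z\Phi'(z)e^{-\Phi(z)}\le(1+\Phi(z))e^{-\Phi(z)}\le1 .$$
So $\rho\ln W(u)$ has density at most $1/\rho=4/\Delta$.

Now condition on all the exponential variables except those of scale $\Delta$ indexed by $U$. This fixes the other summands of $f(u)$ and leaves the law of $W_\Delta(u)$ unchanged. It also fixes $f(v)$ whenever $d(u,v)\ge\Delta=4\rho$, since then $\varphi(v,c)=0$ for every $c\in U$. This proves (a).

**Step 3: nearby points at one scale.** Put
$$\Gamma(v)=\ln\frac{|B(v,8\rho)|}{|B(v,\rho/4)|}.$$
We show that if $\eta=d(u,v)/\rho\le1/4$, then
$$\ln W(u)-\ln W(v)\le\eta\,\big(6\Gamma(v)+2+Y(v)\big). \tag{2}$$

Any $z$ giving a nonzero term in $\gamma(u)$ or $\gamma(v)$ has $d(z,v)\le3\rho/4$. For such $z$, we have $B(z,7\rho)\subseteq B(v,8\rho)$ and $B(z,\rho)\supseteq B(v,\rho/4)$, so $\lambda(z)\le\Gamma(v)$. It follows that
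$$\gamma(u),\gamma(v)\le\Gamma(v)\qquad\text{and}\qquad|\gamma(u)-\gamma(v)|\le2\eta\Gamma(v).$$
Moreover, $|\varphi(u,c)-\varphi(v,c)|\le\eta$. The exponents in $a(u,c)$ and $a(v,c)$ therefore differ by at most $6\eta\Gamma(v)$, which gives
$$a(u,c)\le e^{6\eta\Gamma(v)}a(v,c)\qquad\text{for all } c. \tag{3}$$

Let $c$ attain the maximum in $W(u)$. Then $d(u,c)<2\rho$, so $d(v,c)\le3\rho$ and $1/\varepsilon_c\le|B(v,7\rho)|$. There are two cases.

- If $\varphi(v,c)\ge1/2$, then $a(v,c)\le2W(v)$.
- If $\varphi(v,c)<1/2$, then $a(v,c)\le e^{-\lambda(v)}|B(v,7\rho)|=|B(v,\rho)|$. By (1), this is at most $(1+Y(v))W(v)$.

In both cases $a(v,c)\le(2+Y(v))W(v)$. Using (3),
$$W(u)\le e^{6\eta\Gamma(v)}\big(\varphi(v,c)+\eta\big)a(v,c)\le e^{6\eta\Gamma(v)}\big(1+\eta(2+Y(v))\big)W(v).$$
Taking logarithms gives (2).

**Step 4: proof of (b).** Let $\Xi=2s+2\ln(8n)$. For fixed $v$, the variables $Y_\Delta(v)$ are independent and $\mathbb E e^{Y_\Delta(v)/2}=2$. Hence
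$$\Pr\Big[\sum_\Delta Y_\Delta(v)>\Xi\Big]\le2^se^{-\Xi/2}\le\frac1{8n}.$$
With probability at least $7/8$, this sum is at most $\Xi$ for every $v$. Assume this event.

The two radii in $\Gamma_\Delta(v)$ differ by a factor $2^5$. Telescoping gives $\sum_\Delta\Gamma_\Delta(v)\le5\ln n$.

Fix $u,v$ and write $\delta=d(u,v)$. Consider the contribution of each scale to $f(u)-f(v)$.

- If $\rho\ge4\delta$, it is at most $\delta(6\Gamma_\Delta(v)+2+Y_\Delta(v))$, by (2).
- If $\rho<4\delta$, it is at most $\rho\ln n+4\delta Y_\Delta(v)$, by (1). These values of $\rho$ sum to at most $8\delta$.

Thus
$$f(u)-f(v)\le\delta\,(38\ln n+2s+4\Xi)\le L\delta ,$$
and the same holds with $u$ and $v$ exchanged. Finally, (1) gives $|f(u)|\le\Delta^*(\ln n+\Xi)\le L\Delta^*$. ∎

## 4. Congestion after the delays

If balls contain little work, then after the delays so do time intervals.

**Lemma 5.** *In the setting of Lemma 4, suppose that $X$ has diameter at most $\Delta^*$. Let $b\in\mathcal D$ and $\kappa\ge1$. Let $(P_j)_{j\in X}$ be independent random variables in $[0,4b]$, jointly independent of $f$, such that*
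$$\sum_{j\in B(u,\Delta)}\mathbb EP_j\le\kappa\Delta\qquad\text{for all }u\in X\text{ and all }\Delta\in\mathcal D\text{ with }\Delta\ge b. \tag{4}$$
*Let $(I_j)_{j\in X}$ be fixed intervals of length $b$, and let $Z=\sum_jP_j\,\mathbf 1[f(j)\in I_j]$. Then for every $\theta>0$,*
$$\Pr[Z\ge16\kappa sb\,\theta]\le2e^{-\theta}.$$

*Proof.* Put $Z_j=P_j\mathbf 1[f(j)\in I_j]$ and $\mu=8\kappa sb$. Lemma 4(a) and (4), both at scale $\Delta^*$, give $\mathbb EZ\le4\kappa b\le\mu$.

Fix $h\ge1$ and points $j_1,\dots,j_h$, not necessarily distinct. Let $S=\{j_1,\dots,j_h\}$ and $\Pi=Z_{j_1}\cdots Z_{j_h}$. We split $\sum_j\mathbb E[\Pi Z_j]$ into three parts.

1. The terms with $j\in S$ contribute at most $4bh\,\mathbb E\Pi$.

2. If $j\notin S$, then $P_j$ is independent of $\Pi$, so $\mathbb E[\Pi Z_j]\le\mathbb EP_j\,\mathbb E\Pi$. The points with $d(j,S)\le b$ lie in $h$ balls of radius $b$. By (4), those outside $S$ contribute at most $\kappa bh\,\mathbb E\Pi$.

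3. Every remaining $j$ satisfies $\Delta<d(j,S)\le2\Delta$ for some $\Delta\in\mathcal D$ with $b\le\Delta<\Delta^*$. Conditioning on the values of $f$ on $S$ and using Lemma 4(a),
$$\mathbb E[\Pi Z_j]\le\frac{4b}{\Delta}\,\mathbb EP_j\,\mathbb E\Pi .$$
For a given $\Delta$, these points lie in $h$ balls of radius $2\Delta$. By (4), they contribute at most $8\kappa bh\,\mathbb E\Pi$. There are at most $s-1$ values of $\Delta$.

Altogether, $\sum_j\mathbb E[\Pi Z_j]\le h\mu\,\mathbb E\Pi$. Summing over $j_1,\dots,j_h$ gives $\mathbb EZ^{h+1}\le h\mu\,\mathbb EZ^h$, and hence $\mathbb EZ^h\le h!\,\mu^h$ for all $h$. Therefore $\mathbb Ee^{Z/(2\mu)}\le\sum_{h\ge0}2^{-h}=2$. Markov's inequality completes the proof. ∎

## 5. Proof of Theorem 3

### 5.1 Groups and parameters

For $T=1,2,4,\dots$, let $X_T=\{j:T/2<C_j\le T\}$. These groups partition the jobs, because $C_j\ge q_j\ge1$. We will schedule each nonempty group by itself, ignoring release dates, within time $\alpha T$. Here $\alpha\ge1$ does not depend on $T$.

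This suffices. Run group $X_T$ during $[\alpha T,2\alpha T]$. These intervals have disjoint interiors. Precedence between groups is respected because $j\prec k$ implies $C_j<C_k$. Each $j\in X_T$ has $r_j\le C_j\le\alpha T$, and it completes by $2\alpha T<4\alpha C_j$.

From now on, fix a nonempty group $X=X_T$. Balls are taken inside $X$, which has diameter at most $2T$ by (L3).

Let $\ell$ be the power of two with $\log_2n\le\ell<2\log_2n$. Let $N=\ell^\nu$ be the least power of $\ell$ with $N\ge n$. Then $N\le n\ell$ and $\nu=O(\log n/\log\log n)$. Define the scales and the frame sizes by
$$\mathcal D=\Big\{\frac TN,\frac{2T}N,\frac{4T}N,\dots,2T\Big\},\qquad 
\mathcal B=\Big\{T,\frac T\ell,\dots,\frac T{\ell^\nu}\Big\}\subseteq\mathcal D .$$
Thus $s=|\mathcal D|=O(\log n)$, and Lemma 4 applies with $L=O(\log n)$.

### 5.2 Choosing machines

We need one fractional assignment that has small load on all balls at all scales.

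**Lemma 6.** *One can compute in polynomial time a probability distribution $(\hat x_{ij})_i$ for each $j\in X$, supported on machines with $p_{ij}\le4q_j$, such that*
$$\sum_{j\in B(u,\Delta):\ q_j\le\Delta}p_{ij}\hat x_{ij}\le\kappa\Delta \tag{5}$$
*for all machines $i$, all $u\in X$ and all $\Delta\in\mathcal D$. Here $\kappa=1500\,\ell$ in general and $\kappa=12$ for UMPS.*

*Proof.* For UMPS, take $\hat x=x$ and apply (L5) with $k=u$ and $R=2\Delta$. A job counted in (5) has $x_{ij}=1$, $p_{ij}=q_j\le R$ and $y_{iju}\le d(j,u)\le R/2$. It therefore contributes at least $p_{ij}/2$ to (L5). So the sum in (5) is at most $6R=12\Delta$.

In the general case, define for $j,k\in X$
$$V_\Delta(j)=\sum_{k'\in X}e^{-d(j,k')/\Delta}\in[1,n],\qquad 
\pi_\Delta(j,k)=\frac{e^{-d(j,k)/\Delta}}{V_\Delta(j)} .$$
Each $\pi_\Delta(j,\cdot)$ is a probability distribution on $X$. The triangle inequality gives
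$$\pi_\Delta(j,k)\le e^2\,\pi_\Delta(u,k)\qquad\text{if }d(j,u)\le\Delta. \tag{6}$$
By Jensen's inequality,
$$\ln\frac{V_{2\Delta}(j)}{V_\Delta(j)}=\ln\sum_k\pi_\Delta(j,k)\,e^{d(j,k)/(2\Delta)}\ge\sum_k\pi_\Delta(j,k)\frac{d(j,k)}{2\Delta}.$$
Summing over scales and telescoping,
$$\sum_{\Delta\in\mathcal D}\sum_{k\in X}\pi_\Delta(j,k)\frac{d(j,k)}\Delta\le2\ln n. \tag{7}$$

For each pair with $x_{ij}>0$, put
$$A_{ij}=\frac1{x_{ij}}\sum_{\Delta\in\mathcal D}\sum_{k\in X}\pi_\Delta(j,k)\frac{y_{ijk}}\Delta .$$
By (L4) and (7), $\sum_ix_{ij}A_{ij}\le2\ln n\le\tfrac32\ell$.

Discard every pair with $p_{ij}>4q_j$ or $A_{ij}>8\ell$. Keep every pair with $p_{ij}\le4q_j$ and $A_{ij}\le6\ell$. The other pairs may be treated arbitrarily, so it is enough to compute $A_{ij}$ approximately.

By Markov's inequality, the kept pairs of each job have total $x$-mass at least $1-\frac14-\frac14=\frac12$. Normalize them to obtain $\hat x$. Then $\hat x_{ij}\le2x_{ij}$.

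Fix $i,u,\Delta$ and put $R=16\ell\Delta$, which is a power of two. Consider a kept pair $(i,j)$ counted in (5). It has $p_{ij}\le4\Delta\le R$. Since $A_{ij}\le8\ell$, it also has $\sum_k\pi_\Delta(j,k)\,y_{ijk}/R\le x_{ij}/2$. Together with (6), this gives
$$\hat x_{ij}\le2x_{ij}\le4\sum_k\pi_\Delta(j,k)\Big(x_{ij}-\frac{y_{ijk}}R\Big)^+\le4e^2\sum_k\pi_\Delta(u,k)\Big(x_{ij}-\frac{y_{ijk}}R\Big)^+ .$$
Multiply by $p_{ij}$, sum over these $j$, and apply (L5) for each $k$. The sum in (5) is at most $12e^2R\le1500\,\ell\Delta$. ∎

### 5.3 The schedule of a group

Number the jobs of $X$ in a topological order, with $\operatorname{rank}(j)\in\{1,\dots,|X|\}$. Let $b_j$ be the smallest element of $\mathcal B$ that is at least $q_j$. It exists because $q_j\le C_j\le T$. Either $b_j=T/N$ or $b_j<\ell q_j$, so
$$q_j\le b_j\le\ell q_j+T/N. \tag{8}$$
The numbers $b_j$ take at most $\beta$ distinct values, where $\beta=\nu+1$ in general. If all finite processing times equal one, then every $q_j=1$ and we take $\beta=1$.

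The algorithm has four steps.

1. Independently assign each job $j$ to a machine $\sigma(j)$ drawn from $(\hat x_{ij})_i$.
2. Independently of $\sigma$, draw $f$ from Lemma 4 and set
$$\tau_j=(L+\ell)\,C_j+\frac TN\operatorname{rank}(j)+f(j).$$
3. Put $j$ in the *frame* $(t_j,b_j)$, where $t_j=b_j\lfloor\tau_j/b_j\rfloor$.
4. Execute the nonempty frames $(t,b)$ one after another in nondecreasing order of $t$, breaking ties arbitrarily. Within a frame, each machine runs its assigned jobs back to back. The frame ends when all machines have finished.

**Feasibility.** Suppose the event of Lemma 4(b) holds, and let $j\prec k$ be jobs of $X$. By (L3), (L2) and (8),
$$\begin{aligned}
\tau_k-\tau_j&\ge(L+\ell)(C_k-C_j)+T/N-L\,d(j,k)\\
&\ge\ell(C_k-C_j)+T/N\\
&\ge\ell q_k+T/N\ \ge\ b_k .
\end{aligned}$$
Hence $t_k>\tau_k-b_k\ge\tau_j\ge t_j$. The frame of $j$ therefore ends before the frame of $k$ begins, and the schedule is feasible.

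**Length.** On the same event, every $j$ satisfies $|\tau_j|\le H$, where $H=(3L+\ell+1)T$.

Call a frame $(t,b)$ *relevant* if $b$ is one of the values $b_j$, $t\in b\mathbb Z$, and $[t,t+b)$ meets $[-H,H]$. The set of relevant frames is deterministic. On the event above it contains every nonempty frame.

For each $b$ there are at most $2H/b+2\le3H/b$ relevant frames. So their total number is at most $F=3\beta(3L+\ell+1)N$. Put $\theta=\lceil\ln(16mF)\rceil$, which is $O(\log n)$ because $m\le n^2$.

Fix a relevant frame $(t,b)$ and a machine $i$. Let $P_j=p_{ij}$ if $b_j=b$ and $\sigma(j)=i$, and let $P_j=0$ otherwise. We check the hypotheses of Lemma 5.

- The $P_j$ are independent of each other and of $f$. They lie in $[0,4b]$, since a nonzero $P_j$ is at most $4q_j\le4b$.
- If $b_j=b$ and $\Delta\ge b$, then $q_j\le\Delta$. So (5) implies (4).
- The condition $\tau_j\in[t,t+b)$ says that $f(j)$ lies in a fixed interval $I_j$ of length $b$.

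The variable $Z$ of Lemma 5 is then exactly the load of machine $i$ in this frame. It exceeds $16\kappa sb\theta$ with probability at most $2e^{-\theta}\le1/(8mF)$.

By a union bound, with probability at least $3/4$, the event of Lemma 4(b) holds and every relevant frame $(t,b)$ lasts at most $16\kappa sb\theta$. The frames of each size $b$ then take total time at most
$$\frac{3H}b\cdot16\kappa sb\theta=48H\kappa s\theta .$$
So the schedule is feasible and has length at most $\alpha T$, where
$$\alpha=48\,\beta\,(3L+\ell+1)\,\kappa s\theta=O(\beta\kappa\log^3n).$$

In general $\beta=O(\log n/\log\log n)$ and $\kappa=O(\log n)$. Unit lengths give $\beta=1$, and UMPS gives $\kappa=12$. These are the four bounds of Theorem 1.

### 5.4 Running time

There are at most $n$ nonempty groups. For each one, we check feasibility and the bound $\alpha T$ exactly, and we repeat the experiment if a check fails.

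Finite precision suffices. The denominators in the definition of $a(u,c)$ are at least $1/n$, and $W(u)\ge1/(1+Y(u))$. Thus, for any inverse polynomial $\zeta$, polynomially many random bits and bit operations compute every $\tau_j$ to within $\zeta T$, except with probability $\zeta$.

There are polynomially many endpoints of relevant frames. By Lemma 4(a) at scale $2T$, the probability that some $\tau_j$ lies within $\zeta T$ of one of them is at most $\zeta\cdot\operatorname{poly}(n)$. For a sufficiently small inverse polynomial $\zeta$, each trial therefore succeeds with probability at least $1/2$.

This proves Theorem 3, and with it Theorem 1. ∎

## 6. A consequence for graph bandwidth

The bandwidth of a graph is the minimum, over orderings of its vertices, of the largest difference between the positions of adjacent vertices. A standard lower bound is the local density
$$D=\max_{v,\ \rho\ge1}\frac{|B(v,\rho)|-1}{2\rho}.$$
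Feige's method [Fe], with the embeddings of [KLMN], gives bandwidth $O(D\log^{3.5}n)$. The best previous approximation ratio I know of is $O(\log^3n\,(\log\log n)^{1/4})$, obtained by semidefinite programming [DV, Lee].

**Corollary 7.** *For every $n$-vertex graph, an ordering of bandwidth $O(D\log^3n)$ can be found in expected polynomial time.*

*Proof.* Components can be ordered separately, so assume that the graph is connected and has an edge. Then $D\ge1/2$, and $|B(v,\Delta)|\le4D\Delta$ for all $\Delta\ge1$.

Apply Lemmas 4 and 5 to the shortest-path metric, with $\mathcal D=\{1,2,4,\dots,2^{\lceil\log_2n\rceil}\}$, $b=1$, $P_j=1$ and $\kappa=4D$. Take a union bound over the $O(Ln)$ unit intervals covering $[-L\Delta^*,L\Delta^*]$. With probability at least $3/4$, the function $f$ is $L$-Lipschitz and each interval $[t,t+1)$, $t\in\mathbb Z$, contains $O(D\log^2n)$ of its values.

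Order the vertices by $\lfloor f\rfloor$. Each edge spans at most $L+1=O(\log n)$ of these intervals, which gives the bound. Precision and repetition are handled as in Section 5.4. ∎

## 7. What remains open

The exponents in Theorem 1 do not match the known lower bounds. Our ratios also depend on $n$ even when $m$ is small. They therefore leave open a second conjecture of [D22], which asserts $(\log n)^{1-\varepsilon}$-hardness for unit-length UMPS with polylogarithmically many machines.
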